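\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\KHM}{\mathit{KHM}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Sg}{\Sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Genus bounds beyond the basic classes of a $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an adjunction inequality for a family of knot surgered
$4$-manifolds with fundamental group $\ZZ$, in which the genus of the knot
replaces the degree of its Alexander polynomial. It yields infinitely many
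pairwise non-diffeomorphic, non-symplectic $4$-manifolds that are
homeomorphic to a symplectic one and have its Seiberg--Witten invariants in
every finite cover.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The Seiberg--Witten invariants of a closed oriented smooth $4$-manifold $X$
with $b^+>1$ can be collected into the function
$$
 \m(X,h)=\sum_{\s}\m(X,\s)\,e^{\la c_1(\s),h\ra},\qquad h\in H_2(X;\RR),
$$
which is defined up to an overall sign \cite{KMbook}. The finitely many
classes $\kappa=c_1(\s)$ that occur in it are the basic classes. They satisfy
\begin{equation}
 2g(\Sg)-2\geq \Sg^2+|\kappa\cdot\Sg|
 \label{eqn:adj}
\end{equation}
for every connected embedded surface $\Sg$ with $g(\Sg)\geq1$ and
$\Sg^2\geq0$. The canonical class of a symplectic form is one of them
\cite{T1}.

Basic classes first appeared in Donaldson theory, for manifolds of simple
type \cite{KMstr}. Mu\~noz \cite{Mu} showed that when $b_1=0$ they govern the
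Donaldson invariants without that hypothesis. He did so by studying the
eigenvalues of operators on the Fukaya--Floer homology of a hypersurface.
This leaves the question of how much of the smooth topology the basic classes
capture.

The standard test is the knot surgery of Fintushel and Stern \cite{FS1}. It
replaces a neighbourhood of an essential torus $T\subset X$ of square zero by
$S^1\x M_K$, where $M_K$ is the exterior of a knot $K\subset S^3$. The
resulting manifold $X_K$ has
\begin{equation}
 \m(X_K,h)=\pm\Delta_K(e^{2h\cdot T})\,\m(X,h),
 \label{eqn:FS}
\end{equation}
where $\Delta_K$ is the symmetrized Alexander polynomial (see \cite{FS1}, and
\cite{MT,T2} for general essential tori). Suppose that $X$ is symplectic, that
$X_K$ is homeomorphic to $X$, and that $K$ is a non-trivial knot with
$\Delta_K=1$. Is $X_K$ diffeomorphic to $X$? Is it symplectic? Does the genus
of $K$ affect the genera of surfaces in $X_K$? Formula \eqref{eqn:FS} answers
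none of these questions.

There are results when the fundamental group retains information about the
knot. Kronheimer \cite{Kr} bounded the genus of surfaces in $S^1\x Y$ by the
Thurston norm of $Y$. Friedl and Vidussi \cite{FV} and Ni \cite{Ni} used finite
covers to decide when $S^1\x Y$, or a knot surgered torus bundle, is
symplectic. In \cite{FS2} manifolds with equal invariants are told apart by
the invariants of their covers.

We answer all three questions for an $X$ in which neither the fundamental
group nor the invariants of finite covers can help. Let $X$ be the fibre sum
of $T^4$ with two rational elliptic surfaces $E(1)$, along two linear tori
$T_1$ and $T_2$. Let $T$ be a third linear torus. (The precise choices are
made in section~\ref{sec:3}.) Then $X$ is symplectic, with $\pi_1=\ZZ$,
$b^+=4$ and $b^-=20$. Every $X_K$ is homeomorphic to $X$, and
\begin{equation}
 \m(X_K,h)=\pm4\,\Delta_K(e^{2h\cdot T})\sinh(h\cdot T_1)\sinh(h\cdot T_2).
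 \label{eqn:SW}
\end{equation}
Write $g(K)$ for the Seifert genus, and $\deg\Delta_K\leq g(K)$ for the highest
exponent in $\Delta_K$. Our main result is the following.

\begin{thm}
\label{thm:main}
Let $K$ be any knot. Every closed connected oriented surface $\Sg\subset X_K$
with $g(\Sg)\geq1$ and $\Sg^2\geq0$ satisfies
$$
 2g(\Sg)-2\ \geq\ \Sg^2+|\Sg\cdot T_1|+|\Sg\cdot T_2|+2g(K)\,|\Sg\cdot T|.
$$
\end{thm}

\begin{rem}
By \eqref{eqn:SW}, the inequality \eqref{eqn:adj} gives the same bound with
$\deg\Delta_K$ in place of $g(K)$. The improvement is sharp. There is a surface
$R\subset X_K$ of genus $g(K)+1$ with $R^2=R\cdot T_1=R\cdot T_2=0$ and
$R\cdot T=1$, and it gives equality. When $\Delta_K=1$ every basic class
vanishes on $R$.
\end{rem}

\begin{thm}
\label{thm:sympl}
If $\deg\Delta_K<g(K)$, then $X_K$ has no symplectic structure.

In particular, let $K$ be a non-trivial knot with $\Delta_K=1$. Then $X_K$ is
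not symplectic, although there is a homeomorphism from $X_K$ to the symplectic
manifold $X$ which identifies the Seiberg--Witten invariants of all finite
covers.
\end{thm}

The smooth structure of $X_K$ remembers more than the genus of $K$. Let
$r_i(K)$ be the rank of the monopole knot homology $\KHM(K,i)$ of \cite{KMsut}.

\begin{thm}
\label{thm:hfk}
If $X_K$ is diffeomorphic to $X_{K'}$, then $r_i(K)=r_i(K')$ for all $i$. Hence
the diffeomorphism type of $X_K$ determines the genus of $K$ and whether $K$ is
fibred, and $X_K\cong X$ only for the unknot. The knots with $\Delta_K=1$ give
infinitely many smooth structures on $X$.
\end{thm}

\begin{rem}
Cut $X_K$ along a hypersurface $Y$ dual to a generator of $H^1$. The resulting
cobordism acts on the Floer homology of $Y$, and $\m(X_K,h)$ is the supertrace
of this operator. Following the lead of \cite{Mu}, we look at the individual
eigenvalues. Some of them cancel in the supertrace of every power of the
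operator, so no finite cover sees them. The point of theorem~\ref{thm:main} is
that they still obey an adjunction inequality, even for surfaces that cross
$Y$.

The idea of extracting invariants from the iterates of this operator is not
ours. It appears in work of Fr\o yshov \cite{Fr}, and in related forms in
\cite{Ga,LR,LRS}. Proposition~\ref{prop:spec} is a version of it with local
coefficients.
\end{rem}

\begin{rem}
The method needs $b_1>0$. It does not settle the three questions for simply
connected $X$, and it does not address the existence of manifolds of non-simple
type raised in \cite{Mu}. The manifold $X_K$ is symplectic when $K$ is fibred
\cite{FS1}, and we have not proved the full converse. That would follow from an
analogue for $X_K$ of the theorem of Kutluhan and Taubes \cite{KT} on
$S^1\x Y$.
\end{rem}

Section~\ref{sec:2} collects what we need from monopole Floer homology and
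defines the spectrum of a $4$-manifold with $b_1>0$. The manifolds $X_K$ are
described in section~\ref{sec:3}, and their Floer operator is computed in
section~\ref{sec:4}. Theorem~\ref{thm:main} is proved in section~\ref{sec:5},
and theorems~\ref{thm:sympl} and~\ref{thm:hfk} in section~\ref{sec:6}.

\section{Monopole Floer homology}
\label{sec:2}

Let $Y$ be a closed connected oriented $3$-manifold and $\eta$ a real $1$-cycle
in $Y$. We write $\HM(Y;\eta)$ for the reduced monopole Floer homology with
coefficients in the real local system $\Gamma_\eta$ of \cite[\S3.7]{KMbook}. It
is a finite dimensional real vector space, and it is a direct sum over the
spin$^c$ structures of $Y$. We use the following results of Kronheimer and
Mrowka.

\medskip
\noindent\textbf{(A) Functoriality} \cite[\S\S3.4--3.7, 23--26]{KMbook}.
Let $W$ be a connected cobordism from $Y_0$ to $Y_1$, and $\nu$ a real $2$-chain
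in $W$ with $\bd\nu=\eta_1-\eta_0$. There is a map, defined up to an overall
sign,
$$
 \HM(W;\nu)=\sum_{\s}\HM(W,\s;\nu):\HM(Y_0;\eta_0)\to\HM(Y_1;\eta_1),
$$
where the sum has finitely many non-zero terms. These maps compose, and
$(I\x Y,I\x\eta)$ induces the identity. Adding a $2$-cycle $z$ to $\nu$
multiplies the term of $\s$ by $e^{\la c_1(\s),z\ra}$. Reading $W$ as a
cobordism from $-Y_1$ to $-Y_0$ gives the transposed map.

\medskip
\noindent\textbf{(B) Adjunction} \cite[\S\S39.3, 40]{KMbook},
\cite[\S2]{KMsut}.
Suppose that $\HM(W,\s;\nu)\neq0$. Then
$$
 |\la c_1(\s),S\ra|\leq-\chi(S)-S^2
$$
for every closed connected surface $S\subset W$ of positive genus with
$S^2\geq0$. In particular $c_1(\s)$ vanishes on tori of square zero. Taking
$W=I\x Y$, only those spin$^c$ structures whose $c_1$ vanishes on all embedded
tori contribute to $\HM(Y;\eta)$.

\medskip
\noindent\textbf{(C) Gluing along $T^3$} \cite[\S\S3.7--3.10, 38.2]{KMbook},
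\cite[\S\S2, 3]{KMsut}.
If $[\eta']\neq0$ in $H_1(T^3;\RR)$, then $\HM(T^3;\eta')$ has dimension one. A
compact $4$-manifold $N$ with boundary $T^3$, together with a $2$-chain $\nu_N$
with boundary $\eta'$, defines a vector $\psi(N,\nu_N)$ in this space. Suppose
that $(N,\nu_N)$ is contained in the interior of $(W,\nu)$. Then $\HM(W;\nu)$ is
a linear function of $\psi(N,\nu_N)$, and this function depends only on the
complement of $N$ with its $2$-chain. The same holds for the invariant $\m$ of a
closed manifold with $b^+>1$.

\medskip
\noindent\textbf{(D) Excision} \cite[\S3]{KMsut}.
Let $F\subset Y$ and $F'\subset Y'$ be non-separating tori. Let $\eta$ and
$\eta'$ be cycles that meet them in one point each, with the same non-zero
weight. Cut along the tori and glue crosswise, matching these points, to obtain
$(Y'',\eta'')$. Then the excision cobordism induces an isomorphism
$\HM(Y;\eta)\otimes\HM(Y';\eta')\cong\HM(Y'';\eta'')$.

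\medskip
From now on $N$ denotes the complement in $E(1)$ of a neighbourhood of a regular
fibre, and $D=T^2\x D^2$. We identify their boundaries in the usual way, and
write $\mu=\mathrm{pt}\x\bd D^2$ for the meridian.

\begin{lem}
\label{lem:ratio}
Let $d\neq0$, and let $\nu_N$ and $\nu_D$ be $2$-chains in $N$ and $D$ with
boundary $d\mu$. Then $\psi(N,\nu_N)=\pm2\sinh(d)\,\psi(D,\nu_D)$.
\end{lem}

\begin{proof}
Let $N'$ be the complement of a fibre in $E(2)$, with the chain given by $d$
times a section. By (C) it defines a linear function $\ell$ on $\HM(T^3;d\mu)$.
Gluing $N'$ to $D$ gives $E(2)$, and gluing it to $N$ gives $E(3)$. In both
cases the resulting $2$-cycle $h$ meets the fibre $F$ with multiplicity $\pm d$.
Since $\m(E(n),h)=\pm(2\sinh(h\cdot F))^{n-2}$, we get
$$
 \ell(\psi(D,\nu_D))=\pm1,\qquad \ell(\psi(N,\nu_N))=\pm2\sinh d.
$$
The lemma follows because $\HM(T^3;d\mu)$ has dimension one.
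\end{proof}

Now let $Z$ be a closed connected oriented $4$-manifold, let
$\alpha\in H^1(Z;\ZZ)$ be primitive, and let $h\in H_2(Z;\RR)$. Choose a
connected hypersurface $Y$ dual to $\alpha$, and a cycle representing $h$ that
is transverse to $Y$. Cutting along $Y$ gives a cobordism $W$ from $Y$ to itself
and a chain $\nu$ from a cycle $\eta$ to itself. Put
$$
 F(h)=\HM(W;\nu):\HM(Y;\eta)\to\HM(Y;\eta).
$$

\begin{defn}
The \emph{spectrum} of $(Z,\alpha,h)$ is the multiset of absolute values of the
non-zero complex eigenvalues of $F(h)$, counted with algebraic multiplicity.
\end{defn}

\begin{prop}
\label{prop:spec}
The spectrum depends only on $Z$, $\pm\alpha$ and $h$.
\end{prop}

\begin{proof}
Changing the cycle that represents $h$ by a boundary conjugates $F(h)$ by the
map of a product cobordism. Changing the sign of $\alpha$ transposes $F(h)$.

Let $Y'$ be a second hypersurface, with operator $F'(h)$. In the infinite cyclic
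cover, the lifts $Y_j$ of $Y$ and $Y'_j$ of $Y'$ are compact and separate the
two ends. So we can number them, and choose $n$, so that $Y_0$, $Y'_0$, $Y_n$,
$Y'_n$ are disjoint and occur in this order. Let $A$ be the map of the region
between $Y_0$ and $Y'_0$, and $B$ that of the region between $Y'_0$ and $Y_n$.
The region between $Y_n$ and $Y'_n$ is a translate of the first one. Hence
$$
 BA=\pm F(h)^n,\qquad AB=\pm F'(h)^n .
$$
The operators $AB$ and $BA$ have the same non-zero eigenvalues with the same
multiplicities.
\end{proof}

\section{The manifolds $X_K$}
\label{sec:3}

Let $P$ be a torus with an open disc removed, and let $a,b\subset P$ be simple
closed curves meeting in one point. Let $c$ denote the circle factor of
$P\x S^1$. Define
$$
 Y=Y_K=(P\x S^1)\cup M_K,
$$
where the meridian of $K$ is glued to $c$ and the longitude to $\bd P$. For the
unknot this is $T^3$. The group $H_1(Y)$ is free on $a,b,c$. The group $H_2(Y)$
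is free on the tori
$$
 T_1=a\x c,\qquad T_2=b\x c
$$
and the surface $R$, which is the union of $P$ and a Seifert surface of minimal
genus. So $R$ has genus $g(K)+1$. We orient it so that $R\cdot c=1$.

Let $I=[0,1]$. Remove from $I\x Y$ neighbourhoods of $\{\frac13\}\x T_1$ and
$\{\frac23\}\x T_2$, and glue in copies $N_1$ and $N_2$ of $N$. We make the
gluing so that meridians go to meridians and so that $c$ goes to a vanishing
cycle of $E(1)$. Call the resulting cobordism $W$, and let $X_K$ be obtained by
identifying its two ends. We regard $Y$, and with it $T_1$, $T_2$ and $R$, as
contained in $X_K$. We write $\mu_j$ for the meridian in $\bd N_j$.

Let $X$ be the manifold obtained from the unknot, and let
$$
 T=(I/\bd I)\x\{\mathrm{pt}\}\x c,\qquad \mathrm{pt}\in P\setminus(a\cup b).
$$
Then $X_K$ is the result of knot surgery on $X$ along a parallel copy of $T$. We
orient $T$ so that $R\cdot T=1$. In particular $[T]$ is primitive.

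\begin{lem}
\label{lem:top}
The cobordism $W$ is simply connected. The manifold $X_K$ has $\pi_1=\ZZ$,
$b^+=4$ and $b^-=20$, and $X$ is symplectic. There is a homeomorphism $X_K\to X$
under which, for every $n\geq1$, the $n$-fold covers satisfy
$$
 \m(X_K^{(n)},h)=\pm\Delta_K(e^{2h\cdot T^{(n)}})\,\m(X^{(n)},h),
$$
where $T^{(n)}$ is the preimage of $T$.
\end{lem}

\begin{proof}
Since $N$ is simply connected, $\pi_1(W)$ is the quotient of $\pi_1(Y)$ by the
normal closure of $a,b,c$. The knot group is normally generated by $c$, so this
quotient is trivial. Therefore $\pi_1(X_K)=\ZZ$. Each copy of $N$ adds $12$ to
the Euler characteristic and $-8$ to the signature, which gives $b^\pm$.

With coordinates $s,a,b,c$ on $T^4$, the form
$(ds+da+db)\wedge dc+da\wedge db$ is symplectic, and it is non-zero on $T_1$,
$T_2$ and $T$. So $X$ is a symplectic sum \cite{Go}.

There is a map from $M_K$ to the exterior of the unknot which is the identity on
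the boundary and a homology equivalence. It induces a map $X_K\to X$ of degree
one which is an isomorphism on $\pi_1$. The preimage of $S^1\x M_K$ in the
universal cover is $\RR\x M_K$. By the Mayer--Vietoris sequence, the map on
universal covers is a homology equivalence. It therefore induces an isometry of
the equivariant intersection forms on $\pi_2$. Both manifolds are smooth and
have fundamental group $\ZZ$, so this isometry is realized by a homeomorphism
\cite[\S10.7]{FQ}, \cite{StW}. The homeomorphism and the degree one map then
agree on $H_2$ of every finite cover.

Finally, $T^{(n)}$ is a connected torus which meets a lift of $R$ once, and
$X_K^{(n)}$ is obtained from $X^{(n)}$ by knot surgery along it. So the formula
is \eqref{eqn:FS}.
\end{proof}

The cobordism $W$ contains some further surfaces. Let $\rho_1=a\x\mu_1$ and
$\rho_2=b\x\mu_2$ be the rim tori, which have square zero. The curve
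$c\subset\bd N_j$ bounds a vanishing disc in $N_j$. Its self-intersection is
$-1$ relative to the framing by a constant vector field on $\bd N_j=T^3$. Join
the two discs by the annulus $(\text{arc})\x c$, where the arc lies in
$I\x(a\cap b)$. A normal vector field to this annulus that is invariant along
$c$ has no zeros, and gives the constant framing at both ends. We obtain a
sphere $\sigma\subset W$ with
$$
 \sigma^2=-2,\qquad \sigma\cdot\rho_1=1,\qquad \sigma\cdot T=0,
$$
for a suitable orientation. It meets a parallel copy of $\rho_1$ transversally
in a single point.

\begin{lem}
\label{lem:sigma}
Suppose that $\HM(W,\s;\nu)\neq0$ for some chain $\nu$. Then
$\la c_1(\s),\sigma\ra=0$, and $c_1(\s)$ takes the same value on the copies of
$R$ at the two ends of $W$.
\end{lem}

\begin{proof}
Smoothing the intersection point of $\sigma$ and $\rho_1$ gives a torus of
square zero. By (B), $c_1(\s)$ vanishes on $\rho_1$, $\rho_2$ and
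$\sigma+\rho_1$, and hence on $\sigma$. The $3$-chain $I\x R$ meets the two
removed tori in $a$ and $b$. So the two copies of $R$ differ in $H_2(W)$ by
$\pm\rho_1\pm\rho_2$.
\end{proof}

\section{The shape of the Floer operator}
\label{sec:4}

By (B), the spin$^c$ structures that contribute to $\HM(Y;\eta)$ have $c_1$
vanishing on $T_1$ and $T_2$. So $c_1$ is Poincar\'e dual to $2i\,c$ for some
$i\in\ZZ$, and we get a decomposition
$$
 \HM(Y;\eta)=\bigoplus_i V_i(\eta),\qquad
 \la c_1,R\ra=2i\ \text{ on }V_i(\eta).
$$
By lemma~\ref{lem:sigma}, every map $\HM(W;\nu)$ preserves the index $i$.

\begin{lem}
\label{lem:rank}
If $\eta\cdot T_1\neq0$, then $\dim V_i(\eta)=r_i(K)$.
\end{lem}

\begin{proof}
Up to isomorphism, $V_i(\eta)$ depends only on the homology class of $\eta$.
Write this class as $d\,b+u$, with $d\neq0$ and $u$ in the span of $a$ and $c$.

Suppose first that $u=0$. The manifold $Y$ is the closure of the sutured knot
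exterior that is used in \cite[\S5]{KMsut}, with distinguished torus $T_1$.
Hence $V_i(d\,b)$ is $\KHM(K,i)\otimes\RR$, by \cite[\S\S4, 5]{KMsut}.

In general, apply (D) to $T_1\subset Y$ and
$T_1\x\mathrm{pt}\subset T_1\x S^1=T^3$. On $T^3$ take the cycle
$d(\mathrm{pt}\x S^1)-u$, with $u$ placed in a parallel torus. The reglued
manifold is $Y$ again, and its cycle is homologous to $d\,b$. Since the Floer
homology of $T^3$ has dimension one, $\HM(Y;\eta)\cong\HM(Y;d\,b)$. In the
excision cobordism the outgoing copy of $R$ is homologous to the sum of the
incoming copy and the torus $a\x S^1\subset T^3$. So the isomorphism preserves
$i$.
\end{proof}

We recall from \cite[\S\S5, 6]{KMsut} that
\begin{equation}
 r_i(K)=r_{-i}(K),\qquad r_{g(K)}(K)>0,\qquad r_i(K)=0\ \text{ for }|i|>g(K),
 \label{eqn:KHM}
\end{equation}
and that $r_{g(K)}(K)=1$ if and only if $K$ is fibred.

Call $h\in H_2(X_K;\RR)$ \emph{regular} if $h\cdot T_1\neq0$ and
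$h\cdot T_2\neq0$. Regular classes form a dense open set. Indeed $S^1\x b$ and
$S^1\x a$, completed by sections of the $N_j$, are cycles dual to $T_1$ and
$T_2$. Note that $h\cdot T_j=\pm\eta\cdot T_j$, so lemma~\ref{lem:rank} applies
when $h$ is regular.

\begin{prop}
\label{prop:scalar}
If $h$ is regular, then $F(h)$ acts on $V_i(\eta)$ as multiplication by
$$
 \lambda_i(h)=\pm4\,e^{2i\,h\cdot T}\sinh(h\cdot T_1)\sinh(h\cdot T_2).
$$
Moreover \eqref{eqn:SW} holds.
\end{prop}

\begin{proof}
Let $\nu$ be the chain in $W$ obtained by cutting $h$. It meets $\bd N_j$ in a
cycle of class $d_j\mu_j+u_j$. Here $d_j=\pm h\cdot T_j$, the class $u_1$ is in
the span of $a$ and $c$, and $u_2$ is in the span of $b$ and $c$.

The part of $\nu$ outside the $N_j$ is a chain in $I\x Y$, and it has the same
boundary $\eta$ at both ends. Hence $u_1+u_2=0$ in $H_1(Y;\RR)$. This forces
$u_1=-u_2$ to be a multiple of $c$. Subtracting a multiple of $\sigma$ from
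$\nu$, we can therefore arrange that $u_1=u_2=0$. This does not change $F(h)$,
by (A) and lemma~\ref{lem:sigma}. Nor does it change $h\cdot T$ or
$h\cdot T_j$. After adding a boundary, $\nu$ meets $\bd N_j$ exactly in
$d_j\mu_j$.

Now replace $N_1$ by $D$, and then $N_2$ by $D$, and complete the chain with
multiples of the meridian discs. By (C) and lemma~\ref{lem:ratio},
$$
 F(h)=\pm4\sinh(d_1)\sinh(d_2)\,\HM(I\x Y;\nu'),
$$
where $\nu'$ is the new chain. We have $\nu'=I\x\eta+z$ for a $2$-cycle $z$,
whose class lies in $H_2(Y;\RR)$. Intersecting with the annulus obtained by
cutting $T$ shows that $z\cdot c=h\cdot T$. By (A), the map $\HM(I\x Y;\nu')$
acts on $V_i(\eta)$ as $e^{\la c_1,z\ra}=e^{2i\,h\cdot T}$. This proves the
first statement.

The same argument applies to the closed manifold, using \eqref{eqn:adj} for the
tori in lemma~\ref{lem:sigma}. It gives
$$
 \m(X_K,h)=\pm4\sinh(h\cdot T_1)\sinh(h\cdot T_2)\,\m(S^1\x Y,h'),
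 \qquad h'\cdot T=h\cdot T.
$$
The manifold $S^1\x Y$ is obtained from $T^4$ by knot surgery along $T$, and
$\m(T^4,\cdot)=\pm1$. So \eqref{eqn:SW} follows from \eqref{eqn:FS} for regular
$h$. Both sides are analytic in $h$, so it holds for all $h$ with a constant
sign.
\end{proof}

\section{Proof of theorem~\ref{thm:main}}
\label{sec:5}

Let $\Sg$ be as in the theorem, and put
$$
 \delta=2g(\Sg)-2-\Sg^2 .
$$
We orient $\Sg$ so that $\Sg\cdot T\geq0$, and make it transverse to $Y$. Let
$\gamma=\Sg\cap Y$. Cutting $\Sg$ along $\gamma$ gives a surface $S\subset W$
from $\gamma$ to $\gamma$.

The plan is to stack many copies of $(W,S)$ and close up the surface at the two
ends. The error caused by closing up is bounded, while the eigenvalue is raised
to a high power.

\medskip
\noindent\emph{Step 1. Closing up the surface.}
Since $W$ is simply connected, there are embedded oriented surfaces
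$C_-,C_+\subset W$, where $C_-$ goes from the empty set to $\gamma$ and $C_+$
goes from $\gamma$ to the empty set. For $n\geq0$, let $W_n$ be the composite of
$n+2$ copies of $W$. It contains the closed embedded surface
$$
 \Sg_n=C_-\cup\underbrace{S\cup\dots\cup S}_{n}\cup\,C_+ .
$$
Choose a generic normal vector field on $\Sg$ without zeros on $\gamma$, and
extend it over $C_\pm$. Counting zeros and adding Euler characteristics, we get
\begin{equation}
 \Sg_n^2=n\Sg^2+\Sg_0^2,\qquad \chi(\Sg_n)=n\chi(\Sg)+\chi(\Sg_0).
 \label{eqn:count}
\end{equation}
The class $\sigma+2\rho_1\in H_2(W)$ has square $2$. Add a large multiple of it
to the relative class of $C_+$, and represent the sum by an embedded surface. In
this way we may assume that $\Sg_0^2\geq0$.

\begin{lem}
\label{lem:bound}
There is a constant $e$, independent of $n$, with the following property. If
$\HM(W_n,\s;\nu)\neq0$ for some chain $\nu$, then
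$$
 |\la c_1(\s),\Sg_n\ra|\leq n\delta+e .
$$
\end{lem}

\begin{proof}
A component of $\Sg_n$ that misses $C_-\cup C_+$ is a compact component of the
preimage of $\Sg$ in the infinite cyclic cover of $X_K$. The deck group is
torsion free, so such a component maps diffeomorphically onto $\Sg$. These
components are translates of one another, so their number $l$ is at most $n$.
Each has positive genus and square $\Sg^2\geq0$, and so (B) applies to it.

Let $\Sg_n'$ be the union of the other components. There are at most $k$ of
them, where $k$ is the number of components of $C_-\sqcup C_+$. By
\eqref{eqn:count},
$$
 (\Sg_n')^2=(n-l)\Sg^2+\Sg_0^2\geq0 .
$$
Join the components of $\Sg_n'$ by tubes and add a trivial handle. The result is
a connected surface of positive genus in the same homology class. Its Euler
characteristic is at least $\chi(\Sg_n')-2k-2$, and (B) applies to it as well.

Adding up these inequalities and using \eqref{eqn:count},
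$$
 |\la c_1(\s),\Sg_n\ra|\leq-\chi(\Sg_n)-\Sg_n^2+2k+2
 =n\delta-\chi(\Sg_0)-\Sg_0^2+2k+2 . \qedhere
$$
\end{proof}

\noindent\emph{Step 2. An upper bound.}
Fix a regular class $h_0$. Let $\nu_0$ be a chain in $W$ obtained by cutting it,
going from $\eta_0$ to $\eta_0$. Let $\nu_{0,n}$ be the union of $n+2$ copies of
$\nu_0$ in $W_n$. Put $g=g(K)$. The space $V=V_g(\eta_0)$ is non-zero, by
lemma~\ref{lem:rank} and \eqref{eqn:KHM}. For $\tau\in\RR$ define
$$
 \Phi_n(\tau)=\HM(W_n;\nu_{0,n}+\tau\Sg_n)\big|_V:V\to V .
$$
Since $\Sg_n$ is a cycle, (A) and lemma~\ref{lem:bound} show that $\Phi_n(\tau)$
is a finite sum
\begin{equation}
 \Phi_n(\tau)=\sum_{|m|\leq n\delta+e}e^{m\tau}\,\Phi_{n,m},
 \label{eqn:upper}
\end{equation}
where the operators $\Phi_{n,m}$ do not depend on $\tau$.

\medskip
\noindent\emph{Step 3. An exact formula.}
On each of the $n$ middle copies of $W$, the chain $\nu_{0,n}+\tau\Sg_n$ is
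$\nu_0+\tau S$. This is the chain obtained by cutting the class
$h_0+\tau[\Sg]$. Let
\begin{align*}
 E_-(\tau)&:V\to V_g(\eta_0+\tau\gamma),\\
 E_+(\tau)&:V_g(\eta_0+\tau\gamma)\to V
\end{align*}
be the maps induced by $(W,\nu_0+\tau C_-)$ and $(W,\nu_0+\tau C_+)$. The
composition law gives
$$
 \Phi_n(\tau)=\pm E_+(\tau)\,F(h_0+\tau[\Sg])^n\,E_-(\tau).
$$
The class $h_0+\tau[\Sg]$ is regular for all large $\tau$. By
proposition~\ref{prop:scalar} the middle operator is then a scalar. Therefore
\begin{equation}
 \Phi_n(\tau)=\pm\lambda_g(h_0+\tau[\Sg])^n\,\Phi_0(\tau)
 \qquad\text{for large }\tau .
 \label{eqn:exact}
\end{equation}

\noindent\emph{Step 4. Comparison.}
At $\tau=0$ we have
$\Phi_0(0)=\pm F(h_0)^2|_V=\pm\lambda_g(h_0)^2\,\mathrm{id}_V\neq0$. So the
finite exponential sum $\Phi_0(\tau)$ is not identically zero. Let $m_0$ be its
largest exponent, so that $\tau^{-1}\log\|\Phi_0(\tau)\|\to m_0$ as
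$\tau\to+\infty$. By proposition~\ref{prop:scalar},
$$
 \lim_{\tau\to+\infty}\tau^{-1}\log|\lambda_g(h_0+\tau[\Sg])|
 =2g\,\Sg\cdot T+|\Sg\cdot T_1|+|\Sg\cdot T_2| .
$$
This also holds if some $\Sg\cdot T_j$ vanishes, because $h_0\cdot T_j\neq0$.
Comparing the growth rates of \eqref{eqn:upper} and \eqref{eqn:exact}, we find
that for every $n$
$$
 n\big(2g\,\Sg\cdot T+|\Sg\cdot T_1|+|\Sg\cdot T_2|\big)+m_0\leq n\delta+e .
$$
The constants $m_0$ and $e$ do not depend on $n$. Dividing by $n$ and letting
$n\to\infty$ proves the theorem. \hfill$\Box$

\section{Proof of theorems~\ref{thm:sympl} and~\ref{thm:hfk}}
\label{sec:6}

\begin{proof}[Proof of theorem~\ref{thm:sympl}]
Suppose that $\omega$ is a symplectic form on $X_K$. With the reversed
orientation, $X_K$ has $b^+=20$ and contains the sphere $\sigma$ of square $+2$.
Its Seiberg--Witten invariants then vanish, so by \cite{T1} the form $\omega$
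induces the given orientation.

Being symplectic is an open condition, and $[T]\neq0$. So after perturbing and
rescaling we may assume that $[\omega]$ is integral and that
$\omega\cdot T\neq0$. Let $\kappa$ be the canonical class of this form.

By Donaldson's theorem \cite{Do}, for large $k$ the class $k[\omega]$ is dual to
a connected symplectic surface $\Sg$. It has $\Sg^2>0$ and
$$
 2g(\Sg)-2=\Sg^2+k\,\kappa\cdot\omega ,
$$
so its genus is positive when $k$ is large. Theorem~\ref{thm:main} gives
$$
 \kappa\cdot\omega\geq|\omega\cdot T_1|+|\omega\cdot T_2|+2g(K)\,|\omega\cdot T| .
$$

On the other hand, $\kappa$ is a basic class by \cite{T1}. The group
$H^2(X_K;\ZZ)$ is torsion free, so a spin$^c$ structure is determined by its
$c_1$. By \eqref{eqn:SW}, $\kappa$ is therefore Poincar\'e dual to
$\pm T_1\pm T_2+2jT$ for some $j$ with $|j|\leq\deg\Delta_K$. Hence
$$
 \kappa\cdot\omega\leq|\omega\cdot T_1|+|\omega\cdot T_2|
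 +2\deg\Delta_K\,|\omega\cdot T| .
$$
Since $\omega\cdot T\neq0$, the two inequalities imply $g(K)\leq\deg\Delta_K$.
This proves the first statement.

A non-trivial knot has $g(K)>0$, and every connected finite cover of $X_K$ is
one of the $X_K^{(n)}$. So the second statement follows from
lemma~\ref{lem:top}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:hfk}]
Let $f:X_K\to X_{K'}$ be a diffeomorphism. It preserves orientations because the
signature is $-16$, and it preserves the generator of $H^1$ up to sign. Write
$T'$ for the surgery torus of $X_{K'}$. Take $h$ in the dense open set where
both $h$ and $f_*h$ are regular. By proposition~\ref{prop:spec}, the spectra for
$h$ and for $f_*h$ agree.

By lemma~\ref{lem:rank} and proposition~\ref{prop:scalar}, the logarithms of the
elements of the first spectrum are
$$
 2i\,h\cdot T+\log|4\sinh(h\cdot T_1)\sinh(h\cdot T_2)|,
 \qquad\text{with multiplicity }r_i(K).
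$$
The symmetry in \eqref{eqn:KHM} shows that the second term is the mean of this
multiset. Subtract the mean from both spectra. We obtain an equality of
multisets
\begin{equation}
 \{\,i\,h\cdot T\ \text{with multiplicity }r_i(K)\,\}
 =\{\,i\,f_*h\cdot T'\ \text{with multiplicity }r_i(K')\,\}.
 \label{eqn:multi}
\end{equation}
Comparing the largest elements gives
$g(K)\,|h\cdot T|=g(K')\,|f_*h\cdot T'|$ on a dense set of $h$. Therefore
$g(K)f_*[T]=\pm g(K')[T']$.

Both $f_*[T]$ and $[T']$ are primitive, so $g(K)=g(K')$. If this genus is zero,
both knots are trivial. Otherwise $f_*[T]=\pm[T']$, and \eqref{eqn:multi} for
any $h$ with $h\cdot T\neq0$ gives $r_i(K)=r_i(K')$ for all $i$.

The statements on the genus, on fibredness and on the unknot now follow from the
properties of the $r_i$ recalled in section~\ref{sec:4}. Finally, let $K_n$ be
the connected sum of $n$ copies of an untwisted Whitehead double of the trefoil.
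Then $\Delta_{K_n}=1$ and $g(K_n)=n$. The manifolds $X_{K_n}$, $n\geq1$, are
pairwise non-diffeomorphic. By theorem~\ref{thm:sympl} none of them is
symplectic, and each is homeomorphic to $X$ with the same Seiberg--Witten
invariants in every finite cover.
\end{proof}

\end{document}
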